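\documentclass{article}
\usepackage[left=3.1cm,right=3.1cm,bottom=4cm]{geometry}
\usepackage{parskip,amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate,1]{label=(\roman*)}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\newcommand\Pb{\mathbb{P}}
\newcommand\B{\mathcal{B}}
\newcommand\Q{\mathcal{Q}}
\newcommand\F{\mathcal{F}}
\newcommand\G{\mathcal{G}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\title{On the John--Nirenberg inequality in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
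We study how the constants in the John--Nirenberg inequality on $\R^d$ depend on $d$. For Euclidean balls we prove that the rate of exponential decay can be chosen independently of $d$, but that the inequality as a whole is not dimension-free: its best constant has exact order $\log d/\log\log d$. For cubes we prove that the decay rate is also dimension-free, and we lower the bound for the best constant from $\sqrt d$ to a power of $\log d$. Both halves of the result for balls come from an estimate for the intersection of two high-dimensional balls, related to estimates of Carneiro and Weigt.
\end{abstract}

\section{Introduction}

Let $\B$ be the family of Euclidean balls in $\R^d$ and $\Q$ the family of cubes with sides parallel to the axes. For such a set $S$, let $\mu_S$ be the uniform probability measure on $S$, and let $f_S=\int f\dd\mu_S$. For a real function $f\in L^1_{\rm loc}(\R^d)$, a family $\F\in\{\B,\Q\}$ and $1\le p<\infty$, put
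\[
\|f\|_{\F,p}=\sup_{S\in\F}\|f-f_S\|_{L^p(\mu_S)},\qquad \|f\|_\F=\|f\|_{\F,1}.
\]
The theorem of John and Nirenberg \cite{JN} provides constants $A,c>0$ such that
\begin{equation}\label{JN}
\mu_S\big(|f-f_S|>t\big)\le A\,e^{-ct}\qquad\text{whenever } \|f\|_\F\le1,\ S\in\F,\ t>0 .
\end{equation}
The classical proof gives a rate $c$ that is exponentially small in $d$. Wik \cite{Wik} improved this for cubes to $c\gtrsim d^{-1/2}$, with a universal $A$, by passing to rectangles whose sides are halved one at a time. The same factor $\sqrt d$ appears in the rearrangement bounds of Burchard, Dafni and Gibara \cite{BDG}. If the norm is taken over all rectangles, the constants do not depend on $d$; see Korenovskii \cite{Ko}. Slavin and Zatitskii \cite{SZ} proved the same for the norms defined by the heat and Poisson kernels. They deduced the rate $c\gtrsim d^{-1/2}$ for balls, with the normalization $\|f\|_{\B,2}\le1$. As far as we know, these are the best bounds available for balls and cubes.

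The problem of removing the dimension from \eqref{JN} has two forms. Let $c_d(\F)$ be the supremum of the rates $c$ for which \eqref{JN} holds with some $A$, which may depend on $d$. Let $J_d(\F)$ be the least $J$ for which it holds with $A=2$ and $c=1/J$.

\begin{question}\label{Q1}
Is $\inf_d c_d(\F)>0$?
\end{question}

\begin{question}\label{Q2}
Does \eqref{JN} hold with both constants independent of $d$? Equivalently, is $\sup_d J_d(\F)<\infty$?
\end{question}

The first form is the one studied in \cite{SZ}. The second is the subject of the work of Cwikel, Sagher and Shvartsman \cite{CSS}, who showed that for cubes it would follow from a geometric statement about pairs of sets. Here we answer Question~\ref{Q1} for both families and Question~\ref{Q2} for balls. The two families need different methods, and we describe them in turn.

\subsection{The case of balls}

Our estimates are related to a recent result of Carneiro and Weigt \cite[Theorem 1.4]{CW} on the centered Hardy--Littlewood maximal function of the unit ball. By following the dependence on $d$ in the volume of the intersection of two balls, they found an intermediate regime,
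\begin{equation}\label{CW}
\mathrm M\chi_{B_1}(x)\sim |x|^{-d}\,\frac{|x|}{\sqrt d}\qquad(2\le|x|\le2\sqrt d),
\end{equation}
which is responsible for the logarithm in their estimate $\sqrt d\log d$ for the growth of the variation. The last factor in \eqref{CW} is a ratio of two widths. On a ball of radius about $|x|$ centered at $x$, the function $z\mapsto|z-x|^2$ is concentrated in a window of length $|x|^2/d$. On $B_1$ it spreads over a window of length $|x|/\sqrt d$.

The same two widths matter for mean oscillation. A ball occupies a shell of relative thickness $1/d$ about its own center, whereas an off-center ball crosses the shells about that point over a range $1/\sqrt d$. On one hand, this lets off-center balls control the oscillation over a Gaussian, which leads to our first result.

\begin{theorem}\label{ThmBallUpper}
There are universal constants $C,c>0$ such that, if $\|f\|_\B\le1$, then
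\[
\mu_B\big(|f-f_B|>t\big)\le C\,d\,e^{-ct}
\]
for every ball $B\subset\R^d$ and every $t>0$. In particular $c_d(\B)\ge c$ for all $d$.
\end{theorem}

On the other hand, the dyadic scales between $1/d$ and $1/\sqrt d$ leave room for a function of height about $\log d$ on the unit sphere that balls of intermediate size barely detect. This gives a negative answer to Question~\ref{Q2}, for the quadratic normalization of \cite{SZ} as well.

\begin{theorem}\label{ThmBallLower}
Let $q\in\{1,2\}$. There is a universal $c>0$ such that, for all large $d$, some bounded function $f$ on $\R^d$ satisfies $\|f\|_{\B,q}\le1$ and
\[
\mu_{B_1}\big(|f-f_{B_1}|>c\log d\big)\ge \frac{c}{(\log d)^q}.
\]
\end{theorem}

Thus no universal rate in \eqref{JN} is compatible with a factor $A=d^{o(1)}$, so a power of $d$ is needed in Theorem~\ref{ThmBallUpper}. Together the two theorems determine the best constants up to universal factors.

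\begin{corollary}\label{CorSharp}
Uniformly in $d\ge3$ and $1\le p<\infty$,
\[
J_d(\B)\sim\frac{\log d}{\log\log d}
\qquad\text{and}\qquad
\sup_{\|f\|_\B\le1}\|f\|_{\B,p}\sim p+(\log d)^{1-\frac1p}.
\]
\end{corollary}

For instance, the best constant in the equivalence of $\|\cdot\|_{\B,1}$ and $\|\cdot\|_{\B,2}$ has order $\sqrt{\log d}$.

\subsection{The case of cubes}

For cubes we replace the Gaussian by the convolution of a cube with itself. Question~\ref{Q1} again has a positive answer.

\begin{theorem}\label{ThmCubeRate}
There are universal constants $C,c>0$ such that, if $\|f\|_\Q\le1$, then
\[
\mu_Q\big(|f-f_Q|>t\big)\le C\,4^d\,e^{-ct}
\]
for every $Q\in\Q$ and every $t>0$. In particular $c_d(\Q)\ge c$ for all $d$.
\end{theorem}

Our last result improves Wik's bound $J_d(\Q)\lesssim\sqrt d$. Its proof compares the subdivisions of a cube into halves and into thirds.

\begin{theorem}\label{ThmCubeLog}
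For $d\ge2$ we have $J_d(\Q)\lesssim(\log d)^{21}$.
\end{theorem}

We have not tried to optimize the exponent. We do not know whether $J_d(\Q)$ is bounded, so Question~\ref{Q2} is not settled here for cubes.

\subsection{Notation}

We write $a\lesssim b$ if $a\le Cb$ with a universal constant $C$, and $a\sim b$ if $a\lesssim b\lesssim a$. The letters $C,c$ denote positive universal constants that may change from line to line. We put $B_r=B(0,r)$. For a probability measure $\mu$ we write $\mu(f)=\int f\dd\mu$ and $\osc_\mu f=\int|f-\mu(f)|\dd\mu$. We often use that $\|f-\mu(f)\|_{L^p(\mu)}\le2\|f-a\|_{L^p(\mu)}$ for every constant $a$, and that the seminorms $\|\cdot\|_{\F,p}$ are invariant under translations and dilations. For $d\le3$ our upper bounds follow from the classical theorem, so in their proofs we assume $d\ge4$.

\section{Preliminaries}

\subsection{The intersection of two balls}

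Let $d\ge3$ and let $X$ be uniformly distributed in $B(y,s)$. Write $X=y+sR\Theta$, where $R^d$ is uniform in $[0,1]$ and $\Theta$ is independent of $R$ and uniform in the unit sphere. The coordinate $\Theta_1$ has variance $1/d$ and density
\begin{equation}\label{theta}
\kappa_d\,(1-t^2)^{\frac{d-3}2}\quad(|t|<1),\qquad\text{where }\kappa_d\sim\sqrt d.
\end{equation}
Since $\E R^{-1}=d/(d-1)$, conditioning on $R$ shows that
\begin{equation}\label{coord}
X_1\text{ has density }\lesssim\sqrt d/s,\qquad \E(X_1-y_1)^2\le s^2/d.
\end{equation}

The distribution function of $|X|^2$ is $w\mapsto|B(y,s)\cap B_{\sqrt w}|/|B(y,s)|$. Volumes of this kind are estimated in \cite[Section 4]{CW}. We need bounds for their derivative in the radius, which we prove directly.

\begin{lemma}\label{LemLens}
Let $d\ge4$ and $y\ne0$. Put $W=|X|^2$, $w_0=|y|^2+s^2$ and $\sigma=s|y|/\sqrt d$. Then:
\begin{enumerate}
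\item the density of $W$ is $\lesssim1/\sigma$ everywhere;
\item $\E|W-w_0|\lesssim\sigma+s^2/d$;
\item if $|y|=s$, the density of $W$ is $\gtrsim1/\sigma$ on $[w_0-\sigma,w_0+\sigma]$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a rotation,
\[
W=|y|^2+s^2R^2+2s|y|R\,\Theta_1 .
\]
Given $R$, the density of $W$ is at most $\kappa_d/(2s|y|R)$, and averaging over $R$ gives (i). Part (ii) follows from $\E(1-R^2)=2/(d+2)$ and $\E|\Theta_1|\le d^{-1/2}$.

For (iii) we may take $|y|=s=1$. The event $R\ge1-1/d$ has probability at least $1-1/e$. On this event, a value $W=w$ with $|w-2|\le d^{-1/2}$ corresponds to
\[
|\Theta_1|=\frac{|w-1-R^2|}{2R}\le\frac{d^{-1/2}+2/d}{3/2}\le\frac{4}{3\sqrt d}.
\]
At such points the density \eqref{theta} is $\gtrsim\sqrt d$, and hence so is the conditional density of $W$ at $w$.
\end{proof}

\subsection{Exponential tails}

Suppose that $\mu(|f-a|>t)\le Ae^{-ct}$ for all $t>0$, where $a\in\R$ and $A\ge2$. Integrating $\min\{1,Ae^{-ct}\}$ gives $|\mu(f)-a|\le(1+\log A)/c$, and hence
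\begin{equation}\label{recenter}
\mu\big(|f-\mu(f)|>t\big)\le eA^2e^{-ct}.
\end{equation}
Also, a probability that is at most $Ae^{-ct}$ is at most $(Ae^{-ct})^{1/\log_2A}=2e^{-ct/\log_2A}$. This explains the equivalence in Question~\ref{Q2}.

We will use the classical martingale form of the John--Nirenberg inequality (see \cite{Ga,GS}), whose short proof we recall.

\begin{lemma}\label{LemMart}
Let $(M_t)$ be a uniformly integrable martingale for a filtration $(\G_t)$, with final value $M_*$, and let $\beta>0$. Assume that it either has continuous paths, or is indexed by $\{0,1,2,\dots\}$ and has increments bounded by $2\beta$. Assume also that $\E[|M_*-M_\tau|\mid\G_\tau]\le\beta$ for every stopping time $\tau$. Then
\[
\Pb\big(|M_*-M_0|>t\big)\le2\cdot2^{-t/(4\beta)}.
\]
\end{lemma}

\begin{proof}
Let $\tau_0=0$, and let $\tau_{k+1}$ be the first time after $\tau_k$ at which $|M_t-M_{\tau_k}|\ge2\beta$. If there is no such time, put $\tau_{k+1}=\infty$ and $M_\infty=M_*$. On $\{\tau_k<\infty\}$, optional stopping gives
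\[
2\beta\,\Pb(\tau_{k+1}<\infty\mid\G_{\tau_k})\le\E\big[|M_{\tau_{k+1}}-M_{\tau_k}|\mid\G_{\tau_k}\big]\le\beta .
\]
Thus $\Pb(\tau_k<\infty)\le2^{-k}$. Since $|M_{\tau_{j+1}}-M_{\tau_j}|\le4\beta$ for every $j$, we have $|M_*-M_0|\le4\beta k$ on $\{\tau_k=\infty\}$.
\end{proof}

\section{Proof of Theorem \ref{ThmBallUpper}}

\subsection{From balls to Gaussians}

Let $\gamma_{x,t}$ be the Gaussian measure with mean $x$ and covariance $tI$, and let $\gamma=\gamma_{0,1}$. The main step is a comparison of norms with no loss in the dimension.

\begin{proposition}\label{PropGauss}
If $\|f\|_\B\le1$, then $\osc_{\gamma_{x,t}}f\lesssim1$ for all $x\in\R^d$ and $t>0$.
\end{proposition}

\begin{proof}
By invariance it is enough to treat $\gamma$. Let $F$ be the average of $f$ over all rotations about the origin, and write $F(x)=h(\log|x|^2)$. Rotations map balls to balls, so $\|F\|_\B\le1$ by convexity.

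\emph{Step 1: the oscillation of $h$.} Let $\ell=1/(2\sqrt d)$ and let $I\subset\R$ be any interval of length $\ell$. Choose $y$ so that $\log(2|y|^2)$ is the midpoint of $I$, and let $B=B(y,|y|)$. By Lemma~\ref{LemLens}(iii), the density of $\log|X|^2$ under $\mu_B$ is $\gtrsim1/\ell$ on $I$. Therefore
\[
\frac1\ell\int_I|h-F_B|\lesssim\int|F-F_B|\dd\mu_B\le1 .
\]
So $h$ has mean oscillation $\lesssim1$ on every interval of length $\ell$. In particular, its averages over two such intervals that overlap by half differ by $O(1)$. Let $I_k$ be the interval of length $\ell$ centered at $\log d+k\ell$, and let $a$ be the average of $h$ over $I_0$. It follows that
\begin{equation}\label{chain}
\frac1\ell\int_{I_k}|h-a|\lesssim1+|k|\qquad(k\in\mathbb Z).
\end{equation}

\emph{Step 2: the radial part.} Under $\gamma$, the variable $\log(|x|^2/d)$ has density
\[
\frac{(d/2)^{d/2}}{\Gamma(d/2)}\,e^{\frac d2(\tau-e^\tau)}\lesssim\sqrt d\,e^{-\frac d2(e^\tau-1-\tau)}\lesssim\sqrt d\,e^{-c\sqrt d\,|\tau|}.
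\]
Here we used Stirling's formula and $e^\tau-1-\tau\gtrsim\min\{\tau^2,|\tau|\}$. Together with \eqref{chain} this gives
\[
\int|F-a|\dd\gamma\lesssim\sum_{k\in\mathbb Z}(1+|k|)\,e^{-c|k|}\lesssim1 .
\]

\emph{Step 3: the full function.} The density of $\gamma$ is radially decreasing, so $\gamma=\int\mu_{B_r}\dd\pi(r)$ for a probability measure $\pi$ on $(0,\infty)$. Since $f_{B_r}=F_{B_r}$,
\[
\int|f-a|\dd\gamma\le\int\big(1+|F_{B_r}-a|\big)\dd\pi(r)\le1+\int|F-a|\dd\gamma\lesssim1 .\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof}

We next use Brownian motion, as in \cite{SZ}. Let $(\xi_t)_{0\le t\le1}$ be a standard Brownian motion in $\R^d$ started at $0$, and let $M_t=\E[f(\xi_1)\mid\G_t]$ for its natural filtration. This martingale has continuous paths. Given $\G_\tau$, on $\{\tau<1\}$, the law of $\xi_1$ is $\gamma_{\xi_\tau,1-\tau}$. By Proposition~\ref{PropGauss}, Lemma~\ref{LemMart} applies with a universal $\beta$, and so
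\[
\gamma\big(|f-\gamma(f)|>t\big)\le2e^{-ct}.
\]
By invariance we may assume that $B=B_{\sqrt d}$. The density of $\gamma$ is at least $(2\pi e)^{-d/2}$ on $B$, and $|B|\sim(2\pi e)^{d/2}/\sqrt d$ by Stirling's formula. Hence $\mu_B\le C\sqrt d\,\gamma$ and
\[
\mu_B\big(|f-\gamma(f)|>t\big)\le C\sqrt d\,e^{-ct}.
\]
The theorem now follows from \eqref{recenter}. \qed

\section{Proof of Theorem \ref{ThmBallLower}}

\subsection{Setup}

Let $d$ be large. Put $\Lambda=\frac14\log d$ and $\eta=d^{-3/4}$, and define
\[
\psi(w)=\min\Big\{\Lambda,\ \log_+\frac{\eta}{|w-1|}\Big\},\qquad
G(x)=\big(1-\Lambda^q\sqrt d\,|x_1|\big)_+ .
\]
Note that $\psi(w)=\Lambda$ for $|w-1|\le1/d$, and that $\psi(w)=0$ for $|w-1|\ge\eta$. Our example is a constant multiple of
\[
f(x)=\psi(|x|^2)\,G(x).
\]
The factor $G$ makes $f$ small on average over large balls, and the factor $\psi$ does so over balls of intermediate size. For small balls we need the following elementary fact.

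\begin{lemma}\label{LemLog}
Let $Z$ be a real random variable with density at most $K$, and suppose that $\E|Z-z|\le K$ for some $z\in\R$. Then
\[
\E\big(\log|Z|-\log(1+|z|)\big)^2\lesssim1+K.
\]
\end{lemma}

\begin{proof}
Let $D=1+|z|$ and $t\ge2$. If $|Z|>e^tD$ then $|Z-z|\ge e^t/2$, which has probability at most $2Ke^{-t}$. Now consider the event $|Z|<e^{-t}D$. If $D\le e^{t/2}$, the density bound shows that its probability is at most $2Ke^{-t/2}$. If $D>e^{t/2}$, the event implies $|Z-z|\ge D-1-e^{-2}D\ge D/3$, so its probability is at most $3Ke^{-t/2}$. Integrating these bounds in $t$ proves the lemma.
\end{proof}

\subsection{The mean oscillation}

We claim that $\|f\|_{\B,q}\lesssim1$. Let $X$ be uniform in a ball $B(y,s)$ that meets the support of $f$.

\emph{Case 1: $s\ge1/4$.} By \eqref{coord},
\begin{equation}\label{large}
\E f(X)^q\le\Lambda^q\,\Pb\big(|X_1|\le\Lambda^{-q}d^{-1/2}\big)\lesssim1 .
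\end{equation}

In the remaining cases $s<1/4$, which forces $1/2\le|y|\le2$. With the notation of Lemma~\ref{LemLens} we then have $\sigma\sim s/\sqrt d$ and $s^2/d\lesssim\sigma$.

\emph{Case 2: $d^{-1/4}\le s<1/4$.} By Lemma~\ref{LemLens}(i),
\[
\E f(X)^2\le\E\,\psi(W)^2\lesssim\frac1\sigma\int_\R\psi^2\le\frac{4\eta}{\sigma}\lesssim\frac{d^{-1/4}}{s}\le1 .
\]

\emph{Case 3: $s<d^{-1/4}$.} By Lemma~\ref{LemLens}(i) and (ii), the variable $Z=(W-1)/\sigma$ satisfies the hypotheses of Lemma~\ref{LemLog} with a universal $K$. Moreover $\psi(W)$ is a $1$-Lipschitz function of $\log|Z|$ with values in $[0,\Lambda]$. Hence there is a number $\psi_0\in[0,\Lambda]$ with $\|\psi(W)-\psi_0\|_2\lesssim1$. By \eqref{coord} we also have $\|G(X)-G(y)\|_2\le\Lambda^qs$. Since $0\le G\le1$,
\[
\|f(X)-\psi_0G(y)\|_2\le\|\psi(W)-\psi_0\|_2+\Lambda\|G(X)-G(y)\|_2\lesssim1+\Lambda^3d^{-1/4}\lesssim1 .
\]
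This proves the claim.

\subsection{Conclusion of the proof}

Let $X=R\Theta$ be uniform in $B_1$. If $R^2\ge1-1/d$ and $|\Theta_1|\le\frac12\Lambda^{-q}d^{-1/2}$, then $f(X)\ge\Lambda/2$. These two events are independent. The first has probability at least $1-e^{-1/2}$, and the second has probability $\gtrsim\Lambda^{-q}$ by \eqref{theta}. On the other hand, $f_{B_1}\lesssim1$ by \eqref{large}. For large $d$ we obtain
\[
\mu_{B_1}\big(|f-f_{B_1}|>\Lambda/4\big)\gtrsim\Lambda^{-q}.
\]
Dividing $f$ by a universal constant completes the proof. \qed

\section{Proof of Corollary \ref{CorSharp}}

\subsection{Upper bounds}

Let $\|f\|_\B\le1$, let $B$ be a ball, and put $g=|f-f_B|$. By Theorem~\ref{ThmBallUpper} there is $T\sim\log d$, with $T\ge3$, such that
\begin{equation}\label{tworanges}
\mu_B(g>t)\le e^{-ct}\qquad(t\ge T).
\end{equation}
Hence $\mu_B(g\chi_{\{g>T\}}>t)\le e^{-ct}$ for all $t>0$, and this part of $g$ has $L^p(\mu_B)$ norm $\lesssim p$. Since $\mu_B(g)\le1$, the rest of $g$ has norm at most $T^{1-1/p}$. This proves the upper bound for $\|f\|_{\B,p}$.

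Now let $J=C_1T/\log T$, with $C_1$ a large universal constant. We check that $\mu_B(g>t)\le2e^{-t/J}$. This is trivial for $t\le2$, and it follows from \eqref{tworanges} for $t\ge T$. For $2\le t\le T$ we have $t/\log(2t)\le T/\log(2T)\le J$, so that $\mu_B(g>t)\le1/t\le2e^{-t/J}$.

\subsection{Lower bounds}

For large $d$, Theorem~\ref{ThmBallLower} with $q=1$ gives
\[
\frac{c}{\log d}\le2\exp\Big(-\frac{c\log d}{J_d(\B)}\Big)
\qquad\text{and}\qquad
\sup_{\|f\|_\B\le1}\|f\|_{\B,p}\gtrsim(\log d)^{1-1/p}.
\]
The first inequality implies $J_d(\B)\gtrsim\log d/\log\log d$. For bounded $d$ it is enough to note that $J_d(\B)\ge1/2$ and $\|f\|_{\B,p}\ge\|f\|_\B$.

Finally, let $f(x)=\log(\sqrt d\,|x_1|)$. By \eqref{coord} and Lemma~\ref{LemLog}, applied to $Z=\sqrt d\,X_1/s$, we have $\|f\|_\B\lesssim1$ and $|f_{B_1}|\lesssim1$. By \eqref{theta} we have $\mu_{B_1}(f<-p)\gtrsim e^{-p}$. Hence $\|f\|_{\B,p}\gtrsim p$ for all $p$ above a universal threshold, and the remaining values of $p$ are trivial. \qed

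\section{Proof of Theorem \ref{ThmCubeRate}}

\subsection{Overlapping cubes}

The maximal correlation $\rho(X,Y)$ of two random variables is the norm of the operator $\phi(Y)\mapsto\E[\phi(Y)\mid X]$ on the square integrable functions of mean zero. It is symmetric in $X$ and $Y$. We use a theorem of Witsenhausen \cite{Wi}: if the pairs $(X_i,Y_i)$, $1\le i\le d$, are independent, then
\begin{equation}\label{tensor}
\rho\big((X_1,\dots,X_d),(Y_1,\dots,Y_d)\big)=\max_i\rho(X_i,Y_i).
\end{equation}

\begin{lemma}\label{LemOverlap}
Let $U,V$ be uniform in $[0,1]^d$. Let $N$ be a random vector with independent coordinates, each of which is the sum of zero, one or two independent fair bits. Assume that $U,V,N$ are independent, and let $\nu$ be the law of $X=N+V+U$. If $\|f\|_\Q\le1$, then $\osc_\nu f\lesssim1$.
\end{lemma}

\begin{proof}
Put $Y=N+V$. We first bound $\rho(X_i,Y_i)$. The density $\theta$ of $Y_i$ lives on an interval $I$ of length $1$, $2$ or $3$, where $1/4\le\theta\le1$. The pair $(X_i,Y_i)$ has density $\theta(y)\chi_{[y,y+1]}(x)$, and the density of $X_i$ is at most $1$. For $\phi\in L^2(I)$ it follows that
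\[
\E\Var\big(\phi(Y_i)\mid X_i\big)\ge\frac12\int_I\int_I\big(\phi(y)-\phi(y')\big)^2\,\theta(y)\theta(y')\,(1-|y-y'|)_+\dd y\dd y' .
\]
Cover $I$ by at most $11$ subintervals of length $1/2$, with consecutive ones overlapping by half. The right-hand side controls the variance of $\phi$ on each of them, and hence it is $\gtrsim\Var\phi(Y_i)$. Thus $\rho(X_i,Y_i)^2\le1-c$.

By \eqref{tensor} we get $\rho(X,Y)^2\le1-c$. In other words,
\[
\Var g(X)\le c^{-1}\,\E\Var\big(g(X)\mid Y\big)
\]
for every bounded measurable $g$. Apply this to $g=\chi_{\{f>t\}}$ and integrate over $t\in\R$. For any random variable $Z$ with an independent copy $Z'$ we have $\int\Var\chi_{\{Z>t\}}\dd t=\frac12\E|Z-Z'|$. Therefore
\[
\osc_\nu f\le\E|f(X)-f(X')|\le c^{-1}\,\E|f(X)-f(X'')|,
\]
where $X'$ is an independent copy of $X$, and $X''$ is a copy that is conditionally independent given $Y$. Given $Y$, the vector $X$ is uniform in the cube $Y+[0,1]^d$. So the last expectation is at most $2$.
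\end{proof}

\subsection{Conclusion of the proof}

Let $\nu_{x,s}$ be the law of $x+s(U+V)$, with $U,V$ independent and uniform in $[0,1]^d$. As in \cite{Wik}, we refine one coordinate at a time. The overlap in Lemma~\ref{LemOverlap} is what removes the loss of $\sqrt d$.

\begin{proposition}\label{PropHat}
If $\|f\|_\Q\le1$, then $\nu_{x,s}(|f-\nu_{x,s}(f)|>t)\le2e^{-ct}$ for all $x\in\R^d$ and $s,t>0$.
\end{proposition}

\begin{proof}
Let $X=x+s(U+V)$. Reveal the binary digits of the $2d$ coordinates of $U$ and $V$ one at a time, with all digits of order $k$ coming before any digit of order $k+1$. Let $\G_n$ be generated by the first $n$ digits, and let $M_n=\E[f(X)\mid\G_n]$. Then $M_n\to f(X)$ almost surely and in $L^1$.

While the digits of order $k$ are being revealed, the conditional law of $X$ is a translate of the law of $2^{-k}s(N+V'+U')$. Here $U',V'$ are uniform in $[0,1]^d$ and collect the digits of higher order, and $N_i$ is the sum of the digits of order $k$ in $U_i$ and $V_i$ that are still hidden. By Lemma~\ref{LemOverlap}, we have $\E[|f(X)-M_n|\mid\G_n]\le\beta$ for a universal $\beta$. Revealing one digit multiplies the conditional law by a density that is at most $2$, so $|M_{n+1}-M_n|\le2\beta$. The claim follows from Lemma~\ref{LemMart}.
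\end{proof}

Given a cube $Q$ of side $s$, choose $x$ so that $Q=x+[s/2,3s/2]^d$. The density of $\nu_{x,s}$ is at least $(2s)^{-d}$ on $Q$, and so $\mu_Q\le2^d\nu_{x,s}$. Theorem~\ref{ThmCubeRate} follows from Proposition~\ref{PropHat} and \eqref{recenter}. \qed

\section{Proof of Theorem \ref{ThmCubeLog}}

\subsection{Setup}

Let $\|f\|_\Q\le1$. We may assume that $Q=[0,1]^d$. Put
\[
\delta=1/d,\qquad Q'=[-2\delta,1]^d,\qquad u(x)=\nu_{x,\delta}(f).
\]
The function $u$ is an average of translates of $f$, so $\|u\|_\Q\le1$. Two cubes of side $\delta$ whose centers differ by at most $\delta/d$ in each coordinate lie in a common cube of side $\delta(1+1/d)$. Its volume is at most $e$ times theirs, so the two averages of $f$ differ by at most $2e$. Averaging once more,
\begin{equation}\label{Lip}
|u(x)-u(x')|\le6\qquad\text{if }\|x-x'\|_\infty\le d^{-2}.
\end{equation}

Now let $x$ be uniform in $Q'$ and, given $x$, let $z$ have law $\nu_{x,\delta}$. On $Q$, the density of $z$ equals $|Q'|^{-1}\ge e^{-2}$. Applying Proposition~\ref{PropHat} to $f(z)-u(x)$, we find that
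\begin{equation}\label{reduce}
\mu_Q\big(|f-u_{Q'}|>2t\big)\le e^2\Big(2e^{-ct}+\mu_{Q'}\big(|u-u_{Q'}|>t\big)\Big).
\end{equation}
It remains to estimate $u$, for which only $O(\log d)$ scales matter, by \eqref{Lip}.

\subsection{Halves and thirds}

By the halves and the thirds of a cube $P$ we mean the $2^d$ and the $3^d$ congruent cubes into which it splits.

\begin{lemma}\label{LemGrids}
Let $E_2$ be a union of halves of $P$ and let $E_3$ be a union of thirds of $P$. Then
\[
\mu_P(E_2\cap E_3)\le\mu_P(E_2)^{3/5}\,\mu_P(E_3)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\epsilon_i\in\{-1,1\}$ record which half of the $i$-th side of $P$ contains $x_i$. Then $\chi_{E_2}$ is a function $\phi$ of $\epsilon$, with Walsh expansion $\sum_{S\subset\{1,\dots,d\}}\hat\phi(S)\prod_{i\in S}\epsilon_i$. Let $\G$ be the $\sigma$-algebra generated by the thirds. The variables $\E[\epsilon_i\mid\G]$ are independent and uniform in $\{-1,0,1\}$. Hence
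\[
\big\|\E[\chi_{E_2}\mid\G]\big\|_2^2=\sum_S(2/3)^{|S|}\hat\phi(S)^2\le\|\phi\|_{5/3}^2=\mu_P(E_2)^{6/5}.
\]
Here we used Bonami's hypercontractive inequality \cite{Bo}, which states that $\sum_Sr^{|S|}\hat\phi(S)^2\le\|\phi\|_{1+r}^2$ for $0\le r\le1$. Since $E_3\in\G$, the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{Conclusion of the proof}

Subtracting a constant, we assume that $u_{Q'}=0$. Let $n=\lceil\log_2(2d^2)\rceil$ and $L=(4n^2)^{10}$. We claim that
\begin{equation}\label{halving}
\mu_{Q'}(u>t+nL+6)\le\tfrac12\,\mu_{Q'}(u>t)\qquad(t\ge0).
\end{equation}

For integers $a,b\ge0$, divide each side of $Q'$ into $2^a3^b$ equal parts, and let $P_{a,b}(x)$ be the resulting cube that contains $x$. We ignore the null set of points on the boundaries of these cubes. Call a cube $P$ of the grid $(a,b)$ \emph{low} if
\[
u_P\le t+(a+b)L .
\]
For such a cube, let $E_2(P)$ be the union of its halves that are not low, and let $E_3(P)$ be the union of its thirds that are not low. These belong to the grids $(a+1,b)$ and $(a,b+1)$, respectively.

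Suppose that $u(x)>t+nL+6$. The cube $P_{0,0}(x)=Q'$ is low. If $a+b=n$, then $P_{a,b}(x)$ has side at most $d^{-2}$, and by \eqref{Lip} it is not low. Among the pairs with $a+b\le n$ for which $P=P_{a,b}(x)$ is low, choose one with $a+b$ maximal. Then $a+b<n$ and $x\in E_2(P)\cap E_3(P)$.

We now estimate this intersection for a low cube $P$. Each half $P'$ in $E_2(P)$ satisfies $u_{P'}>u_P+L$. Since $\|u\|_\Q\le1$, Chebyshev's inequality gives $\mu_P(E_2(P))\le1/L$. Moreover, each cube $P'$ that makes up $E_2(P)$ or $E_3(P)$ satisfies $u_{P'}>t+L$. As $L\ge2$, we have $u>t$ on at least half of $P'$, again by Chebyshev's inequality. Thus both $|E_2(P)|$ and $|E_3(P)|$ are at most $2|P\cap\{u>t\}|$, and Lemma~\ref{LemGrids} yields
\[
|E_2(P)\cap E_3(P)|\le L^{-1/10}\,|E_2(P)|^{1/2}\,|E_3(P)|^{1/2}\le2L^{-1/10}\,|P\cap\{u>t\}| .
\]
Sum this over the low cubes of each grid, and then over the at most $n^2$ pairs $(a,b)$ with $a+b<n$. Since $2n^2L^{-1/10}=1/2$, we obtain \eqref{halving}.

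We have $nL+6\lesssim(\log d)^{21}$. Iterating \eqref{halving} for $u$ and for $-u$ gives
\[
\mu_{Q'}\big(|u|>t\big)\le4\exp\big(-ct/(\log d)^{21}\big).
\]
By \eqref{reduce} and \eqref{recenter}, inequality \eqref{JN} holds for cubes with a universal $A$ and with rate $c/(\log d)^{21}$. The observation after \eqref{recenter} then gives $J_d(\Q)\lesssim(\log d)^{21}$. \qed

\end{document}
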